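# The spectral gap of the giant component of a sparse random graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive an asymptotic formula for the spectral gap of the giant component of $G(n,c/n)$, valid when $c>1$ is fixed and when $c\to1$ with $(c-1)^3n\to\infty$. Earlier results give the gap up to a constant factor. We also prove that the Laplacian spectrum of $G(n,c/n)$ has a Lifshitz tail for every $c\neq1$, and we determine its constant. The proof works inside-out, by decomposing the giant component into a kernel, paths that subdivide the kernel, and a rooted forest. As a consequence we find the uniform mixing time of the random walk on the giant component.

## 1 Introduction

The random walk on the giant component $\mathcal C_1$ of $G(n,c/n)$ has received much attention. Fountoulakis and Reed [8], and independently Benjamini, Kozma and Wormald [1], proved that its mixing time has order $\ln^2n$ for fixed $c>1$. Ding, Lubetzky and Peres [5] showed that the order is $(c-1)^{-3}\ln^2((c-1)^3n)$ when $c\to1$ and $(c-1)^3n\to\infty$. From a typical starting vertex the walk mixes much faster, and Berestycki, Lubetzky, Peres and Sly [2] found sharp asymptotics in that case. The worst-case results lead to the order of magnitude of the spectral gap. They leave open whether the rescaled gap converges, and to what.

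A related problem concerns the proportion of Laplacian eigenvalues of $G(n,c/n)$ in a small interval $(0,\lambda]$. In 1988 Bray and Rodgers [3] predicted, by non-rigorous arguments, that this proportion decays exponentially in $\lambda^{-1/2}$ on both sides of the phase transition. Such decay is called a *Lifshitz tail*. Khorunzhiy, Kirsch and Müller [10] proved that the exponent $1/2$ is correct for $c<1$. Their upper and lower bounds have different constants, and they left the supercritical case open. We know of no later work that determines the constant in either problem.

In this paper we solve both problems, in terms of one explicit integral. We use the inside-out approach that Pittel and Wormald [12] developed for counting connected graphs, and that Sato and Wormald [13] extended to hypergraphs. It treats a random kernel, the subdivision of its edges and a rooted forest separately, and then combines them. Here the forest determines the constant, and the kernel shows that no other part of the graph produces a smaller eigenvalue. We use the probabilistic form of the decomposition, due to Ding, Kim, Lubetzky and Peres [4] and Ding, Lubetzky and Peres [6].

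## 2 Main results

For a real function $f$ on the vertices of a multigraph $G$, let
$$D(f)=\sum_{uv\in E(G)}(f(u)-f(v))^2,\qquad \|f\|^2=\sum_v f(v)^2 .$$
The *Laplacian* is the matrix of the quadratic form $D$. Its eigenvalues are $0=\lambda_1(G)\le\lambda_2(G)\le\cdots$. Let $\gamma(G)$ be the second smallest eigenvalue of $D$ relative to $\sum_v\deg(v)f(v)^2$. This is the spectral gap of the simple random walk on $G$.

For positive $c\ne1$, let $\mu$ be the solution in $(0,1)$ of $\mu e^{-\mu}=ce^{-c}$. Thus $\mu=c$ when $c<1$. Define
$$J=\int_\mu^1\frac{1-s}{s}\sqrt{\frac{\ln(1/s)}{\ln(s/\mu)+\mu-s}}\;ds. \tag{1}$$
For random quantities, $X\sim Y$ means that $X/Y\to1$ in probability.

**Theorem 2.1.** Suppose that $c>1$ is fixed, or that $c\to1$ and $(c-1)^3n\to\infty$. Then
$$\lambda_2(\mathcal C_1)\sim\frac{J^2}{\ln^2((c-1)^3n)}\qquad\text{and}\qquad\gamma(\mathcal C_1)\sim\frac{J^2}{2\ln^2((c-1)^3n)}.$$

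For fixed $c$ we obtain all the small eigenvalues.

**Theorem 2.2.** If $c>1$ is fixed and $2\le j=o(n)$, then $\lambda_j(\mathcal C_1)\sim J^2/\ln^2(n/j)$.

Let $\sigma^+(\lambda)$ and $\sigma^-(\lambda)$ be the limit superior and limit inferior, as $n\to\infty$, of $1/n$ times the expected number of Laplacian eigenvalues of $G(n,c/n)$ in $(0,\lambda]$.

**Theorem 2.3.** For fixed $c\neq 1$ and either choice of sign,
$$\lim_{\lambda\downarrow0}\sqrt\lambda\,\ln\sigma^\pm(\lambda)=\begin{cases}-J&\text{if }c>1,\\-2J&\text{if }c<1.\end{cases}$$

Let $P$ be the transition matrix of the lazy random walk on $\mathcal C_1$ and let $\pi$ be its stationary distribution. The *uniform mixing time* $t_\infty(b)$ is the least $t$ such that $|P^t(x,y)/\pi(y)-1|\le b$ for all $x,y$.

**Corollary 2.4.** For fixed $c>1$ and $b>0$, we have $t_\infty(b)\sim4J^{-2}\ln^3n$.

We do not determine the constant in the total variation mixing time, and we do not treat the critical window.

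## 3 Relation to known formulae

Put $\theta_*=\mu-1-\ln\mu$. For $0\le\theta\le\theta_*$, let $T(\theta)$ be the solution in $[\mu,1]$ of
$$T=\mu e^{\theta-\mu+T},$$
and let $a(\theta)=-\ln T(\theta)$. Substituting $s=T(\theta)$ in (1) gives
$$J=\int_0^{\theta_*}\sqrt{a(\theta)/\theta}\;d\theta. \tag{2}$$

As $c\downarrow1$ we have $\theta_*\sim(c-1)^2/2$ and $a(\theta)\sim\sqrt{2(\theta_*-\theta)}$. Hence $J^2\sim\frac12B(\frac12,\frac54)^2(c-1)^3$, where $B$ is the beta function. In the barely supercritical range, Theorem 2.1 therefore reads
$$\frac1{\gamma(\mathcal C_1)}\sim\frac{4}{B(\frac12,\frac54)^2}\cdot\frac{\ln^2((c-1)^3n)}{(c-1)^3},\qquad \frac{4}{B(\frac12,\frac54)^2}=1.309\ldots$$
This has the same order as the mixing time found in [5].

The obvious source of a small eigenvalue is a bare pendant path. One of length $\ell$ occurs with density about $(ce^{-c})^\ell$ and gives an eigenvalue of about $(\pi/2\ell)^2$. This suggests the value $\frac\pi2(c-\ln c)$ for $J$. However, $a(\theta)<\theta_*+1-\theta$ and $\theta_*+1=c-\ln c$, so (2) shows that $J$ is always strictly smaller. The trees that attain $J$ in Section 7.2 are paths carrying branches that grow towards the free end.

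## 4 Basic definitions and the random model

The *core* of a graph is its maximal subgraph of minimum degree at least 2. A connected graph with more edges than vertices consists of its core and a forest rooted at the core vertices. We call the trees of this forest *bushes*. Such a core is called a *pre-kernel*. It is a subdivision of a multigraph of minimum degree at least 3, the *kernel*.

Write $\varepsilon=1-\mu$. Let $\mathcal T_s$ be a Galton–Watson tree with Poisson($s$) offspring, and let $\mathcal T=\mathcal T_\mu$. A variable $\ell$ is *geometric* if $\mathbb P(\ell=i)=\varepsilon\mu^{i-1}$ for $i\ge1$.

**Theorem 4.1** ([4, Theorem 2], [6, Theorem 1])**.** Let $c$ be as in Theorem 2.1. Generate a multigraph $H$ as follows.

1. *(Kernel)* Let $\nu$ be normal with mean $c-\mu$. Its variance is $1/n$ if $c$ is fixed, and $1/((c-1)n)$ otherwise. Take $n$ independent Poisson($\nu$) variables, conditioned on those that are at least 3 having even sum. Let $K$ be the random multigraph from the configuration model whose degrees are the variables that are at least 3.
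2. *(Pre-kernel)* Replace the edges $e$ of $K$ by paths of independent geometric lengths $\ell_e$.
3. *(Forest)* Attach to each vertex an independent copy of $\mathcal T$ as its bush.

Then every graph property that holds asymptotically almost surely (a.a.s.) for $H$ holds a.a.s. for $\mathcal C_1$.

Let $K$ have $N$ vertices and $M$ edges. Since $\nu\sim c-\mu=\Theta(c-1)$, a.a.s. both $N$ and $M$ are $\Theta((c-1)^3n)$.

For $U\subseteq V(K)$, let $\operatorname{vol}U$ be the sum of the degrees $d_v$ in $K$ over $v\in U$. Let $\partial U$ be the set of edges of $K$ leaving $U$. We call $K$ an *$\alpha$-expander* if $|\partial U|\ge\alpha\operatorname{vol}U$ whenever $\operatorname{vol}U\le M$. The next lemma is well known (see [1, 4]), and we include its short proof.

**Lemma 4.2.** There is an absolute constant $\alpha>0$ such that $K$ is a.a.s. an $\alpha$-expander.

*Proof.* Condition on the degrees. Let $s\le M$ and put $b_s=\binom{2M}s$. As $N\le2M/3$, at most $\sum_{i\le s/3}\binom Ni\le(s+1)b_s^{1/3}$ sets have volume $s$.

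If such a set has $|\partial U|<\alpha s$, then some $r>(1-\alpha)s$ of its half-edges are paired among themselves. There are at most $(e/\alpha)^{\alpha s}$ ways to choose them. By the log-concavity of binomial coefficients, each choice has probability
$$\binom M{r/2}\Big/b_r\le b_r^{-1/2}\le b_s^{-(1-\alpha)/2}.$$
Since $b_s\ge(2M/s)^s\ge2^s$, for small $\alpha$ the total probability is at most $\sum_{s\le M}(s+1)(2M/s)^{-s/10}=o(1)$. ∎

From now on we condition on a kernel that is an $\alpha$-expander and has $N$ and $M$ of the order stated above.

## 5 Overview of proof

We use a large parameter $L$ and always put
$$\lambda=(J/L)^2 .$$
The proof has three steps.

1. We estimate the probability that a bush, tied down at its root, has an eigenvalue below about $\lambda$. It is roughly $e^{-L}$. The upper bound also holds for trees assembled from a bounded number of geometric paths with bushes (Section 7).
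2. We show that the kernel reduces the problem for $H$ to such trees. A function on $H$ splits into a part controlled by the expansion of $K$ and a part supported on bounded pieces of $K$, with their paths and bushes (Section 8).
3. We combine these estimates. There are $\Theta((c-1)^3n)$ pieces, so the smallest positive eigenvalue corresponds to $L\sim\ln((c-1)^3n)$ (Section 9).

## 6 Tools

Fix $\mu_0>0$ and assume that $\mu_0\le\mu<1$. In Sections 6–8 the asymptotics are for $L\to\infty$, uniformly in $\mu$. The constants in $\asymp$, and those written $C_0$, depend only on $\mu_0$. Other constants may also depend on parameters that have been declared fixed.

The definition of $T$ gives $a'(\theta)=-1/(1-T(\theta))$ and $\theta_*-\theta=T-1-\ln T$. Consequently
$$1-T(\theta)\asymp a(\theta)\asymp\sqrt{\theta_*-\theta},\qquad\theta_*\asymp\varepsilon^2,\qquad J\asymp\varepsilon^{3/2},\qquad\lambda\asymp\varepsilon^3/L^2. \tag{3}$$

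Write $|t|$ for the number of vertices of a tree $t$. The probability that $\mathcal T_s$ equals a given ordered tree $t$ is $s^{-1}(se^{-s})^{|t|}$ times a factor independent of $s$. So, for $F\ge0$ and $0\le\theta\le\theta_*$,
$$\mathbb E\big[e^{\theta|\mathcal T|}F(\mathcal T)\big]=\frac{T(\theta)}\mu\,\mathbb E F(\mathcal T_{T(\theta)}). \tag{4}$$
For $s<1$, the variable $|\mathcal T_s|$ has mean $1/(1-s)$ and variance $s/(1-s)^3$.

Let $q_h$ be the probability that $\mathcal T_1$ has height at least $h$. Then $q_{h+1}=1-e^{-q_h}$ and $q_h=O(1/h)$, so
$$\mathbb P(\mathcal T_1\text{ has height }h)\le q_h^2/2=O(h^{-2}). \tag{5}$$

The subtrees $t_1,t_2,\dots$ at the children of the root of $\mathcal T$ form a Poisson process. Thus, for $F,G\ge0$,
$$\mathbb E\prod_iF(t_i)=e^{\mu(\mathbb EF(\mathcal T)-1)},\qquad \mathbb E\sum_iG\big(t_i,(t_j)_{j\ne i}\big)=\mu\,\mathbb EG\big(\mathcal T',(t_j)_j\big), \tag{6}$$
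where $\mathcal T'$ is an independent copy of $\mathcal T$.

## 7 Small eigenvalues in the forest

Call a tree with root $o$ *slow* if some function $f$ on it satisfies
$$f(o)^2+D(f)<\lambda\|f\|^2.$$
The term $f(o)^2$ represents an edge from $o$ to a vertex where $f$ vanishes. The empty tree is not slow.

We use two operations on random rooted trees, which may be empty.

- *Joining* takes finitely many independent trees and makes their roots additional children of the root of a new copy of $\mathcal T$.
- *Stretching* takes one tree and applies joining to it $\ell-1$ times in succession, where $\ell$ is an independent geometric variable.

A *$j$-tree* is a random tree built from empty trees by a fixed scheme of at most $j$ operations. In particular, $\mathcal T$ is a 1-tree.

**Theorem 7.1.** For fixed $j$, every $j$-tree is slow with probability at most $e^{-(1-o(1))L}$.

**Theorem 7.2.** Fix $\zeta>0$. For large $L$, the following holds with probability at least $\varepsilon e^{-(1+\zeta)L}$. The tree $\mathcal T$ has $O(L/\varepsilon^2)$ vertices, and it carries a nonzero function $f\ge0$ with $f(o)=0$ and $D(f)\le(1+\zeta)\lambda\|f\|^2$.

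### 7.1 Proof of Theorem 7.1

Fix a small $\eta>0$. On $I=[\eta\theta_*,(1-\eta)\theta_*]$, consider the decreasing function
$$Y(\theta)=(1-\eta)\sqrt{\lambda a(\theta)/\theta}.$$
Put $y_0=Y(\eta\theta_*)$, so that $y_0=O(\varepsilon/L)$. For $0\le y<y_0$, let $\theta(y)$ be the largest $\theta\in I$ with $Y(\theta)\ge y$. For $y\ge y_0$ let $\theta(y)=0$. Define
$$\Phi(y)=\frac1\lambda\int_0^y\theta(z)\,dz,\qquad\Psi(y)=e^{\Phi(y)}.$$
The function $\Phi$ is concave and nondecreasing with $\Phi(0)=0$, and hence it is subadditive. By construction,
$$\theta(y)y^2\le(1-\eta)^2\lambda\,a(\theta(y))\qquad(0\le y<y_0). \tag{7}$$
By (2) and (3),
$$\Phi(y_0)\ge\frac1\lambda\int_IY(\theta)\,d\theta\ge(1-C_0\sqrt\eta)L. \tag{8}$$

Let $g(x)=\min\{x/(1-x),y_0\}$ for $0\le x<1$, and let $g(x)=y_0$ for $x\ge1$. This function is nondecreasing and has Lipschitz constant $(1+y_0)^2$. It satisfies $g(x)\le(1+y_0)x$ and $g(y_0)=y_0$.

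For a tree $t$ whose root has subtrees $t_1,t_2,\dots$, define recursively
$$y(t)=g\Big(\lambda+\sum_iy(t_i)\Big),$$
and put $y(\emptyset)=0$. This is a truncation of the usual Gaussian elimination on a tree (see [9]). Induction gives
$$y(t)\le(1+y_0)^{\operatorname{height}(t)+1}\lambda|t|. \tag{9}$$

We need two lemmas.

**Lemma 7.3.** If $t$ is slow, then $y(t)=y_0$.

**Lemma 7.4.** There is a constant $\delta=\delta(\eta,\mu_0)\in(0,1/2)$ such that, for large $L$ and all $y\in[0,y_0]$,
$$\mu\,\mathbb E\,\Psi\Big(g\Big(\lambda+y+\sum_iy(t_i)\Big)\Big)\le(1-\delta\varepsilon)\Psi(y).$$
Here $t_1,t_2,\dots$ are the subtrees at the children of the root of $\mathcal T$.

We first deduce the theorem. Suppose that we join trees with values $y_1,\dots,y_r$. The value of the result is unchanged if their sum is replaced by $y=\min\{\sum y_i,y_0\}$, and $\Psi(y)\le\prod\Psi(y_i)$. By Lemma 7.4 and independence, the expectation of $\Psi$ for the result is at most $\mu^{-1}\prod\mathbb E\Psi(y_i)$.

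By the same lemma, stretching multiplies the expectation of $\Psi$ by at most
$$\sum_{i\ge0}\varepsilon\mu^i\Big(\frac{1-\delta\varepsilon}\mu\Big)^i=\frac1\delta .$$
So a $j$-tree $t$ has $\mathbb E\Psi(y(t))\le(\mu\delta)^{-j}$. By Lemma 7.3, Markov's inequality and (8), it is slow with probability at most $(\mu\delta)^{-j}e^{-(1-C_0\sqrt\eta)L}$. As $\eta$ is arbitrary, Theorem 7.1 follows. It remains to prove the lemmas.

*Proof of Lemma 7.3.* We show by induction that if $y(t)<y_0$, then for every $f$ and every real $z$,
$$(f(o)-z)^2+D(f)-\lambda\|f\|^2\ge-y(t)z^2 .$$
The lemma is the case $z=0$.

If $y(t)<y_0$, then every $y(t_i)<y_0$, and $x=\lambda+\sum y(t_i)<1$. Apply the induction hypothesis to each $t_i$, with $f(o)$ in place of $z$. It shows that the left side is at least $(f(o)-z)^2-xf(o)^2$. The minimum of this expression over $f(o)$ is $-xz^2/(1-x)=-y(t)z^2$. ∎

*Proof of Lemma 7.4.* Let $h=\lceil\sqrt L/\varepsilon\rceil$, so that $hy_0=o(1)$. Call a tree *short* if its height is less than $h$, and *tall* otherwise. For $d\ge h$ put
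$$\beta_d=\mathbb E\big[\Psi(y(\mathcal T));\ h\le\operatorname{height}(\mathcal T)<d\big].$$
We first choose $\delta$ so that, for large $L$ and every $d\ge h$, the inequality $\beta_d\le\delta\varepsilon$ implies
$$\mu\,\mathbb E\Big[\Psi\Big(g\Big(\lambda+y+\sum_iy(t_i)\Big)\Big);\ \text{all }t_i\text{ have height}<d\Big]\le(1-\delta\varepsilon)\Psi(y) \tag{10}$$
for all $y\in[0,y_0]$.

For $y=y_0$ this is immediate, because $\mu=1-\varepsilon$. So let $y<y_0$, and put
$$\theta=\theta(y),\qquad b=(1+y_0)^2,\qquad\theta'=b(1+y_0)^h\theta=(1+o(1))\theta.$$
In particular, $\theta'\le(1-\eta/2)\theta_*$ for large $L$. The Lipschitz property of $g$ gives
$$g\Big(\lambda+y+\sum_iy(t_i)\Big)\le y+\frac{y^2}{1-y_0}+b\lambda+b\sum_iy(t_i).$$

We separate the terms of the tall trees by the subadditivity of $\Phi$. For each of them,
$$\Phi(by(t_i))\le\Phi(y(t_i))+(b-1)y_0\theta_*/\lambda=\Phi(y(t_i))+O(1).$$
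We bound what remains by the tangent to $\Phi$ at $y$, which has slope $\theta/\lambda$. Using (7) and (9), we obtain for large $L$ and some constant $C$ that
$$\Psi\Big(g\Big(\lambda+y+\sum_iy(t_i)\Big)\Big)\le\Psi(y)\,e^{(1-\eta)a(\theta)+\theta'}\prod_{t_i\text{ short}}e^{\theta'|t_i|}\prod_{t_i\text{ tall}}C\,\Psi(y(t_i)).$$
By (4) and (6), the left side of (10) is at most
$$\Psi(y)\,e^{(1-\eta)a(\theta)}\cdot\mu e^{\theta'-\mu+T(\theta')}\cdot e^{C\beta_d}=\Psi(y)\exp\big((1-\eta)a(\theta)-a(\theta')+C\beta_d\big).$$

Now $\theta'-\theta=o(\varepsilon^2)$, and $|a'|=O(1/\varepsilon)$ on $[0,(1-\eta/2)\theta_*]$. Hence $a(\theta')=a(\theta)-o(\varepsilon)$. Also $a(\theta)\ge\sqrt\eta\,\varepsilon/C_0$ by (3). The exponent is therefore at most
$$-\eta^{3/2}\varepsilon/C_0+o(\varepsilon)+C\delta\varepsilon.$$
For small enough $\delta$ this is at most $-2\delta\varepsilon$, which proves (10).

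We now prove that $\beta_d\le\delta\varepsilon$ for every $d$, by induction starting from $\beta_h=0$. A tree $t$ of height exactly $h$ has $\Phi(y(t))\le\theta_*|t|$, by (9). So by (4) and (5), such trees contribute $O(h^{-2})=O(\varepsilon^2/L)$ to $\beta_{d+1}$.

If the height lies in $(h,d]$, then all the subtrees $t_i$ have height less than $d$ and at least one is tall. Sum over the choice of a tall subtree, and use the second identity in (6) followed by (10). This bounds the contribution of these trees by $(1-\delta\varepsilon)\beta_d$. Thus, for large $L$,
$$\beta_{d+1}\le O(\varepsilon^2/L)+(1-\delta\varepsilon)\delta\varepsilon\le\delta\varepsilon .$$
Hence (10) holds for every $d$. Letting $d\to\infty$ proves the lemma. ∎

### 7.2 Proof of Theorem 7.2

We use a change of measure along a spine, as in [11]. Fix a small $\eta>0$ and put $\theta_0=(1-\eta)\theta_*$. Let $u$ solve
$$u'=\sqrt{\lambda\,a(u^2)},\qquad u(0)=0,$$
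up to the point $x_1$ at which $u^2=\theta_0$. By (3), $x_1=\Theta(L/\varepsilon)$. Define
$$A_1=\int_0^{x_1}a(u^2)\,dx,\qquad A_2=\int_0^{x_1}\frac{u^2}{1-T(u^2)}\,dx .$$
Changing variables gives $A_1=\frac1{2\sqrt\lambda}\int_0^{\theta_0}\sqrt{a(\theta)/\theta}\,d\theta$, and so
$$(\tfrac12-C_0\eta)L\le A_1\le L/2.$$
Moreover, $u''=-\lambda u/(1-T(u^2))$. Integration by parts gives $A_2=A_1-u(x_1)u'(x_1)/\lambda$, and hence by (3)
$$A_1-C_0\eta^{1/4}L\le A_2\le A_1. \tag{11}$$

Let $\ell$ be an integer in $[x_1-1/\varepsilon,x_1]$, and let $v$ be a vertex of $\mathcal T$ at depth $\ell$. Deleting the edges of the path from the root to $v$ leaves trees $t_0,\dots,t_\ell$, in order from the root. Put $\theta_i=u(i)^2$. Call $v$ *good* if
$$\Big|\sum_i\theta_i|t_i|-A_2\Big|\le\eta L\qquad\text{and}\qquad\sum_i|t_i|\le CL/\varepsilon^2,$$
where $C$ is a large constant. By repeated use of (6), the expected number of good vertices at depth $\ell$ is $\mu^\ell$ times the probability that independent copies $t_0,\dots,t_\ell$ of $\mathcal T$ satisfy these two conditions. By (4), this equals
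$$\mu^{-1}\,\mathbb E^*\Big[\exp\Big(-\sum_ia(\theta_i)-\sum_i\theta_i|t_i|\Big);\ \text{both conditions hold}\Big], \tag{12}$$
where under $\mathbb E^*$ the trees are independent and $t_i$ is distributed as $\mathcal T_{T(\theta_i)}$.

The integrands of $A_1$ and $A_2$ are monotone and are $O(\varepsilon)$. Therefore
$$\sum_ia(\theta_i)=A_1+O(1),\qquad\mathbb E^*\sum_i\theta_i|t_i|=A_2+O(1).$$
The variance of $\sum\theta_i|t_i|$ is $O(\ell\,\varepsilon^4\varepsilon^{-3})=O(L)$, and $\mathbb E^*\sum|t_i|=O(L/\varepsilon^2)$. By the inequalities of Chebyshev and Markov, both conditions hold with probability at least $1/2$ under the new measure. So (12) is at least $e^{-(1+2\eta)L}$ for large $L$.

There are at least $1/(2\varepsilon)$ choices of $\ell$, and a tree with a good vertex has at most $CL/\varepsilon^2$ vertices. Hence $\mathcal T$ has a good vertex with probability at least $\varepsilon e^{-(1+3\eta)L}$.

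Given a good vertex, let $f=u(i)$ on $t_i$. Then $f(o)=0$,
$$D(f)\le\int_0^{x_1}(u')^2\,dx=\lambda A_1,\qquad\text{and}\qquad\|f\|^2\ge A_2-\eta L.$$
By (11), the theorem follows on choosing $\eta$ small in terms of $\zeta$. ∎

## 8 Kernels and pre-kernels

The use of connected sets in this section comes from [8], and the view of $\mathcal C_1$ as an expander with decorations comes from [1]. To avoid losing a constant factor, we apply expansion only to level sets of large volume, and we treat the others by Theorem 7.1.

Fix a large integer $k$, and assume that $L\ge k$ and $M\ge k$. The *interior* of an edge $e$ of $K$ is the union of the bushes at the internal vertices of its path. Let $m_e$ be the number of vertices in the interior of $e$, and let $m_v$ be the number in the bush of a kernel vertex $v$.

A *cell* is a set of vertices of $H$ of one of three kinds:

1. the bush of a kernel vertex, without its root;
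2. the interior of an edge of $K$;
3. for a connected set $U\subseteq V(K)$ with $\operatorname{vol}U<k$, the union $R(U)$ of the bushes at $U$ and the interiors of all edges with an end in $U$.

A cell is *slow* if some $f$ that vanishes outside it satisfies $D(f)<\lambda\|f\|^2$.

The kernel has at most $N2^s$ connected sets of volume $s$. Indeed, such a set can be recovered from one of its vertices by a search that records, for each of its $s$ half-edges, whether the other end lies in the set. In particular there are $O(M)$ cells.

Give each kernel vertex the weight
$$w_v=\varepsilon^2m_v+\sum_{e\ni v}(\varepsilon\ell_e+\varepsilon^2m_e),$$
where loops are counted twice. Put $w(U)=\sum_{v\in U}w_v$. A connected set $U\subseteq V(K)$ is *heavy* if $w(U)>A(\operatorname{vol}U+L)$, where $A$ is the constant in the next lemma.

**Lemma 8.1.** Each cell is slow with probability at most $e^{-(1-o(1))L}$. There is a constant $A\ge2$, depending only on $\mu_0$, such that each connected set of volume $s$ is heavy with probability at most $16^{-s}e^{-2L}$.

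**Proposition 8.2.** There is a constant $C_1$, depending only on $\mu_0$, with the following property. If $H$ has no slow cell and no heavy set, then
$$\lambda_2(H)\ge(1+C_1/k)^{-2}\lambda.$$
Moreover, for every $\xi\in(0,1)$,
$$\frac1{\gamma(H)}\le(2+\xi)\frac{(1+C_1/k)^2}\lambda+\frac6{\alpha^2}\max_e\ell_e+\frac2\xi .$$

**Proposition 8.3.** Let $\mu$ be fixed, and let $X$ be the number of positive Laplacian eigenvalues of $H$ below $(1+C_1/k)^{-2}\lambda$. Conditionally on $K$,
$$\mathbb EX\le Me^{-(1-o(1))L}\qquad\text{and}\qquad\operatorname{Var}X=O(M).$$

We prove these statements in order.

*Proof of Lemma 8.1.* If a cell of the first or second kind is slow, then so is the corresponding 1-tree, and Theorem 7.1 applies.

For $R(U)$, choose a spanning tree of $K[U]$ and an edge $e_0\in\partial U$. For every other kernel edge with an end in $U$, delete one end edge of its path, so that its interior hangs from a single vertex of $U$. What remains of $H[R(U)]$ is a tree. Root it at the vertex adjacent, along the path of $e_0$, to the outer end of $e_0$. This tree is a $2k$-tree, with one joining for each vertex of $U$ and one stretching for each kernel edge meeting $U$. Deleting edges can only decrease $D$, so the tree is slow whenever the cell is slow. Theorem 7.1 applies again.

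For the second statement, (4) gives
$$\mathbb Ee^{\theta m_v}=\frac{T(\theta)}\mu,\qquad\mathbb Ee^{r\ell_e+\theta m_e}=\frac{\varepsilon e^r}{1-e^rT(\theta)}\quad\text{for }r<a(\theta).$$
By (3), there is a constant $\kappa=\kappa(\mu_0)>0$ for which both expressions are at most $C_0$ when $r=2\kappa\varepsilon$ and $\theta=2\kappa\varepsilon^2$. Each edge is counted at most twice in $w(U)$, so independence gives $\mathbb Ee^{\kappa w(U)}\le C_0^{2s}$. Markov's inequality now gives the claim for large $A$. ∎

*Proof of Proposition 8.2.* Given any function on $H$, subtract a median of its values on $K$ with respect to volume, and consider the positive and negative parts separately. Since $D(f)\ge D(f^+)+D(f^-)$, it suffices to consider $f\ge0$ whose restriction $\varphi$ to $V(K)$ has support of volume at most $M$. We first show that
$$\|f\|\le(1+C_1/k)\sqrt{D(f)/\lambda}, \tag{13}$$
which gives the bound on $\lambda_2$.

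*Splitting $f$.* For $t\ge0$, let $B_t$ be the union of the components of $K[\{\varphi>t\}]$ that have volume at least $k$. These sets decrease as $t$ increases. Put
$$\varphi_1(v)=\int_0^\infty\mathbf 1[v\in B_t]\,dt,\qquad\varphi_2=\varphi-\varphi_1 .$$
Let $uv$ be an edge of $K$ with $\varphi(u)\ge\varphi(v)$. For $t<\varphi(v)$, its ends lie in the same component of $K[\{\varphi>t\}]$. Therefore
$$0\le\varphi_1(u)-\varphi_1(v)\le\varphi(u)-\varphi(v),$$
and so the increments of $\varphi_1$ and $\varphi_2$ along an edge never have opposite signs.

Extend $\varphi_1$ to a function $f_1$ on $H$ that is linear along each path and constant on each bush. Put $f_2=f-f_1$. The cross term in $D(f_1+f_2)$ is
$$2\sum_{e=uv}\frac{(\varphi_1(u)-\varphi_1(v))(\varphi_2(u)-\varphi_2(v))}{\ell_e}\ge0.$$
Hence $D(f_1)$ and $D(f_2)$ are both at most $D(f)$.

*The function $f_2$.* Let $U$ be a component of the subgraph of $K$ induced by $\{\varphi_2>0\}$. We claim that $\operatorname{vol}U<k$.

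Suppose that adjacent vertices $u,v\in U$ have $\varphi_1(u)>\varphi_1(v)$. Choose $t$ with $\varphi_1(v)<t<\min\{\varphi_1(u),\varphi(v)\}$. Then $u\in B_t$ and $\varphi(v)>t$, so $v\in B_t$, a contradiction. Thus $\varphi_1$ is constant on $U$. For $t$ slightly above this constant, $U$ is a connected subset of $\{\varphi>t\}$ that is disjoint from $B_t$. This proves the claim.

Delete from $H$ the kernel vertices at which $\varphi_2=0$. By the claim, each remaining component lies in a cell. No cell is slow, and $f_2$ vanishes at the deleted vertices. Summing over the components gives
$$\lambda\|f_2\|^2\le D(f_2)\le D(f). \tag{14}$$

*The function $f_1$.* Put $W=\sum_vw_v\varphi_1(v)^2$, so that $\|f_1\|^2\le W/\varepsilon^2$. Each component of $B_t$ has volume at least $k$ and is not heavy. Using expansion, we get
$$w(B_t)\le\frac{2AL}k\operatorname{vol}B_t\le\frac{2AL}{\alpha k}|\partial B_t| .$$
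Integrate against $2t\,dt$ and apply the Cauchy–Schwarz inequality:
$$W\le\frac{2AL}{\alpha k}\sum_{e=uv}|\varphi_1(u)^2-\varphi_1(v)^2|\le\frac{2AL}{\alpha k}\sqrt{D(f_1)}\,\Big(\sum_{e=uv}\ell_e\big(\varphi_1(u)+\varphi_1(v)\big)^2\Big)^{1/2}.$$
The last sum is at most $2W/\varepsilon$. It follows that
$$\|f_1\|^2\le\frac{8A^2L^2}{\alpha^2k^2\varepsilon^3}D(f)\le\frac{C_1^2}{k^2}\cdot\frac{D(f)}\lambda,$$
by (3). Together with (14), this proves (13).

*The random walk.* Direct the edges of each bush away from its root, and direct each path consistently. Every vertex outside $K$ is the head of exactly one edge, and a kernel vertex $v$ is the head of at most $d_v$ edges. For an edge directed from $u$ to $v$,
$$f(u)^2+f(v)^2\le(2+\xi)f(v)^2+\frac2\xi(f(u)-f(v))^2.$$
Summing over the edges gives
$$\sum_v\deg(v)f(v)^2\le(2+\xi)\Big(\|f\|^2+\sum_{v\in V(K)}d_v\varphi(v)^2\Big)+\frac2\xi D(f).$$
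Expansion of the level sets of $\varphi$ gives $\alpha\sum d_v\varphi(v)^2\le\sum_{uv\in E(K)}|\varphi(u)^2-\varphi(v)^2|$. Two applications of the Cauchy–Schwarz inequality then give
$$\sum_{v\in V(K)}d_v\varphi(v)^2\le\frac2{\alpha^2}\sum_{uv\in E(K)}(\varphi(u)-\varphi(v))^2\le\frac2{\alpha^2}\max_e\ell_e\cdot D(f).$$
With (13), this proves the bound on $1/\gamma(H)$. ∎

*Proof of Proposition 8.3.* Mark the kernel vertices and edges whose bushes or interiors are used in the definition of a slow cell. Also mark the vertices of every heavy set, and the edges meeting it. Form $H'$ from $H$ by reducing the bush of each marked vertex to its root, and by replacing the path and interior of each marked edge with a single edge.

A heavy set $U$ of $H'$ would be heavy in $H$, and so would be entirely marked. Its weight in $H'$ would then be at most $2\operatorname{vol}U$, which is impossible.

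Suppose that a function shows a cell of $H'$ to be slow. Extend it to $H$ by giving each removed bush the value at its root, and each removed interior the value at one end of its edge. This preserves $D$, does not decrease the norm, and keeps the support inside the corresponding cell. So that cell is slow in $H$, and it is entirely marked. In $H'$ it then has fewer than $k$ vertices, and functions supported on it satisfy $\|f\|^2\le k^2D(f)$. This is impossible for large $L$. Thus Proposition 8.2 applies to $H'$.

Let $Z\subseteq V(H)$ consist of the bushes of the marked vertices, together with the interiors and ends of the marked edges. A function on $H$ that vanishes on $Z$ restricts to a function on $H'$ with the same norm, the same sum and the same value of $D$. The min–max principle therefore gives $X\le|Z|$.

Since $\mu$ is fixed, the number of vertices that one cell can contribute to $Z$ has bounded moments of every order. By Hölder's inequality and Lemma 8.1, the slow cells contribute at most $Me^{-(1-o(1))L}$ to $\mathbb E|Z|$.

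The number of vertices that a connected set of volume $s$ can contribute has second moment $O(s^2)$. So, by the Cauchy–Schwarz inequality, the heavy sets contribute at most
$$\sum_sN2^s\cdot O(s)\cdot4^{-s}e^{-L}=O(Ne^{-L}).$$
This proves the bound on $\mathbb EX$.

Finally, resample the bush of one kernel vertex, or the path and interior of one kernel edge. The two graphs have the same quadratic forms on functions that vanish on this part, including its kernel vertices. By the min–max principle, $X$ changes by at most the sum of the old and new sizes of the part. These sizes have bounded second moments, so the Efron–Stein inequality gives $\operatorname{Var}X=O(M)$. ∎

## 9 Combining pre-kernels and forests

Call a bush *$\zeta$-slow* if it has the properties in Theorem 7.2. By Chebyshev's inequality, $H$ a.a.s. has $\Omega(M/\varepsilon)$ bushes. Given the pre-kernel, the number of $\zeta$-slow bushes is therefore binomial with mean
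$$\Omega\big(Me^{-(1+\zeta)L}\big). \tag{15}$$

Extend the function on each $\zeta$-slow bush by zero. The resulting functions have disjoint supports with no edges between them. So if there are $j$ such bushes, then
$$\lambda_j(H)\le(1+\zeta)\lambda. \tag{16}$$
Pair each non-root vertex of a bush with the edge to its parent. This shows that each of these functions satisfies, for every $\xi\in(0,1)$,
$$\sum_v\deg(v)f(v)^2\ge(2-\xi)\|f\|^2-D(f)/\xi. \tag{17}$$

By Theorem 4.1, it suffices to prove statements that hold a.a.s. for $H$.

*Proof of Theorem 2.1.* Put $\Lambda=\ln((c-1)^3n)$, so that $N$ and $M$ are $\Theta(e^\Lambda)$. Fix a small $\zeta>0$.

First take $L=(1-\zeta)\Lambda$. Then (15) tends to infinity, so a.a.s. there are two $\zeta$-slow bushes. By (16) and (17),
$$\lambda_2(H)\le(1+\zeta)\lambda,\qquad\gamma(H)\le(1+\zeta+o(1))\lambda/2.$$

Next take $L=(1+\zeta)\Lambda$. By Lemma 8.1, the expected number of slow cells is at most $Me^{-(1-o(1))L}=o(1)$. The expected number of heavy sets is at most $\sum_sN8^{-s}e^{-2L}=o(1)$. Also, a.a.s. $\max_e\ell_e=O(L/\varepsilon)=o(1/\lambda)$. Proposition 8.2 now shows that a.a.s.
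$$\lambda_2(H)\ge(1+C_1/k)^{-2}\lambda,\qquad\gamma(H)\ge(1-o(1))(1+C_1/k)^{-2}\lambda/2 .$$
Since $\zeta$ is arbitrarily small and $k$ is arbitrarily large, the theorem follows. ∎

*Proof of Theorem 2.2.* Here $M=\Theta(n)$. For $L=(1-\zeta)\ln(n/j)$, the mean (15) is $\omega(j)$. So a.a.s. there are at least $j$ $\zeta$-slow bushes, and (16) holds.

For $L=(1+\zeta)\ln(n/j)$, Proposition 8.3 gives $\mathbb EX=o(j)$. Hence a.a.s. $X<j-1$, and so $\lambda_j(H)\ge(1+C_1/k)^{-2}\lambda$. Let $\zeta\to0$ and $k\to\infty$. ∎

*Proof of Theorem 2.3.* We let $n\to\infty$ with $L$ fixed, and then let $L\to\infty$. Recall that $L=J/\sqrt\lambda$. Factors multiplying $\lambda$ that are arbitrarily close to 1 do not affect the claimed limit. We may therefore count eigenvalues in $(0,\lambda)$ for the upper bounds.

Suppose first that $c>1$. By (15) and (16), a.a.s. $\mathcal C_1$ has $\Omega(ne^{-(1+\zeta)L})$ eigenvalues in $(0,(1+\zeta)\lambda]$. This gives the lower bound.

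By Proposition 8.3 and Chebyshev's inequality, a.a.s. $\mathcal C_1$ has at most $ne^{-(1-o(1))L}$ positive eigenvalues below $(1+C_1/k)^{-2}\lambda$. The number of eigenvalues is always at most $n$, so this bound passes to the expectation.

It remains to consider the other components. Conditioned on lying outside $\mathcal C_1$, the component of a given vertex converges in distribution to $\mathcal T$. If a rooted tree has an eigenvalue in $(0,\lambda)$, then it is slow, as one sees by restricting to functions that vanish at the root. By Theorem 7.1, the expected proportion of vertices in such components is at most $e^{-(1-o(1))L}$ in the limit. This completes the case $c>1$.

Now suppose that $c<1$, so that $\mu=c$. The expected number of vertices in components containing a cycle is $O(1)$, and the size of the component of a given vertex has exponential tails, uniformly in $n$. Conditioned on the presence of a given edge, its two sides converge in distribution to independent copies of $\mathcal T$.

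We claim that a tree with an eigenvalue in $(0,\lambda)$ has an edge both of whose sides are slow, when rooted at the ends of the edge (compare [7]). Otherwise, direct each edge away from a side that is not slow, and let $v$ be a sink. No branch at $v$ is slow, so $D(f)\ge\lambda\|f\|^2$ whenever $f(v)=0$. This gives $\lambda_2\ge\lambda$, a contradiction.

Bound the number of eigenvalues of each such component by its order. In the limit, the expected number of eigenvalues in $(0,\lambda)$, divided by $n$, is then at most
$$c\;\mathbb E\big[|\mathcal T|;\ \mathcal T\text{ slow}\big]\;\mathbb P(\mathcal T\text{ slow})\le e^{-(2-o(1))L},$$
by Theorem 7.1 and Hölder's inequality.

Conversely, if both sides of an edge are $\zeta$-slow, then its component has $O(L)$ edges and has an eigenvalue in $(0,(1+\zeta)\lambda]$. By Theorem 7.2,
$$\sigma^-((1+\zeta)\lambda)=\Omega\big(e^{-2(1+\zeta)L}/L\big).$$
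This proves the theorem. ∎

*Proof of Corollary 2.4.* The lazy walk has nonnegative spectrum and spectral gap $\gamma/2$. Hence
$$|P^t(x,y)/\pi(y)-1|\le e^{-\gamma t/2}\big/\min_v\pi(v).$$
A.a.s. $\min\pi=\Omega(1/n)$, so Theorem 2.1 gives the upper bound.

For the lower bound, take $L=(1-\zeta)\ln n$. A.a.s. $H$ has a $\zeta$-slow bush. Let $f\ge0$ be its function and let $S$ be the support of $f$, so that $\pi(S)=O(n^{-1}\ln n)$. Normalize $f$ in $L^2(\pi)$. By (17) and Jensen's inequality,
$$\langle f,P^tf\rangle_\pi\ge\langle f,Pf\rangle_\pi^t\ge\big(1-(1+\zeta+o(1))\lambda/4\big)^t .$$
At $t=t_\infty(b)$, the left side is at most $(1+b)\langle f,1\rangle_\pi^2\le(1+b)\pi(S)$. Therefore
$$t_\infty(b)\ge(1-o(1))\frac{4\ln n}{(1+\zeta)\lambda}.$$
Letting $\zeta\to0$ completes the proof. ∎

## Glossary

| Symbol | Meaning |
|---|---|
| $\mu$, $\varepsilon$ | the solution in $(0,1)$ of $\mu e^{-\mu}=ce^{-c}$, and $1-\mu$ |
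| $\theta_*$, $T$, $a$ | $\theta_*=\mu-1-\ln\mu$, $\;T=\mu e^{\theta-\mu+T}$, $\;a=-\ln T$ |
| $J$ | the constant in (1) and (2) |
| $L$, $\lambda$ | a large parameter, and $(J/L)^2$ |
| $D$ | the Laplacian quadratic form |
| $\mathcal T$ | the Galton–Watson tree with Poisson($\mu$) offspring |
| $H$, $K$ | the model for $\mathcal C_1$, and its kernel |
| $N$, $M$ | the numbers of vertices and edges of $K$ |
| $\ell_e$, $m_e$, $m_v$, $w_v$ | path lengths, sizes of interiors and bushes, and weights |
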